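\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{TheoremA}{Theorem}
\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Assumptions}[Theorem]{Assumptions}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sS}{\mathscr{S}}
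\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\bV}{\mathbf{V}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rk}{rk}

\title{Calabi--Yau threefolds with a K3 pencil in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the lifting problem for smooth projective threefolds fibered in K3 surfaces with at worst rational double points.

If the genus of the base and the positive degree of the Hodge bundle are bounded, these threefolds belong, outside finitely many characteristics, to a single family of finite type over $\Z$. No bound on a polarization is assumed. In particular, every Calabi--Yau threefold with such a pencil lifts to the Witt vectors once the characteristic exceeds an absolute constant.
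\end{abstract}

\tableofcontents

\addsec{Introduction}

A Calabi--Yau threefold over an algebraically closed field $k$ is a smooth projective connected threefold $X$ with trivial canonical bundle and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. The analogous varieties of dimension one and two, elliptic curves and K3 surfaces, always lift from characteristic $p$ to characteristic zero. Calabi--Yau threefolds need not: their third Betti number can vanish, which Hodge theory forbids over $\CC$. It is an open problem whether non-liftable Calabi--Yau threefolds occur in infinitely many characteristics. Members of a family of finite type over $\Z$ lift for almost all $p$, so the difficulty is that nothing is known to confine these varieties to such a family.

We solve this problem for Calabi--Yau threefolds carrying a pencil of K3 surfaces with at worst rational double points. This class contains those with a Lefschetz pencil of K3 surfaces, and it contains the non-liftable threefolds of Schr\"oer \cite{schroeer}. We do not treat worse singular fibers or threefolds without a K3 pencil, and our bound on the characteristic is not effective.

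The natural setting is that of a \emph{K3 fibration} $f\colon X\to B$ over any smooth projective curve (Definition~\ref{def-fib}). Its \emph{Hodge degree} is the degree of $f_*\omega_{X/B}$. If $X$ is Calabi--Yau, then $B=\PP^1$ and the Hodge degree is $2$. Fix integers $g$ and $D$, and consider all K3 fibrations with base of genus $g$ and Hodge degree between $1$ and $D$, over all algebraically closed fields of positive characteristic. The constants below depend only on $g$ and $D$.

\begin{TheoremA}[Theorem~\ref{thm-pic}]\label{A}
There are $p_0$ and $\Delta$ such that, in characteristic $p>p_0$, the Picard lattice of the geometric generic fiber has rank at most $20$ and discriminant at most $\Delta$ in absolute value.
\end{TheoremA}

To prove this, we map K3 surfaces of every degree to one orthogonal Shimura variety, in which the fibration traces out a complete curve of bounded degree. For this we need the polarization to stay primitive in every fiber. This is a real issue at the prime $p$, and we deal with it by a slope estimate in Section~\ref{sec-prim}. In Section~\ref{sec-curves} we show that, for large $p$, the generic point of a curve of bounded degree lifts together with \emph{all} its special endomorphisms. The lift then lies on the special cycle that parametrizes K3 surfaces of the given degree, however large that degree may be.

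Reduction theory converts Theorem~\ref{A} into a relative polarization of bounded degree (Section~\ref{sec-pol}). Using the positivity of the Hodge bundle we arrive at

\begin{TheoremA}[Theorem~\ref{thm-bounded}]\label{B}
There are an integer $N\ge1$, a smooth $\Z[1/N]$-scheme $T$ of finite type and a smooth projective morphism $\mathcal{X}\to T$ such that the total space of each of these fibrations in characteristic $p\nmid N$ is a geometric fiber of $\mathcal{X}\to T$.
\end{TheoremA}

The case $g=0$, $D=2$ gives

\begin{TheoremA}[Corollaries~\ref{cor-lift} and~\ref{cor-cy}]\label{C}
There is an absolute constant $p_0$ such that every Calabi--Yau threefold with a K3 fibration in characteristic $p>p_0$ lifts to a smooth projective scheme over $W(k)$. Its third Betti number is at least $2$, its crystalline cohomology is torsion-free, and its Hodge--de Rham spectral sequence degenerates. Only finitely many Hodge diamonds occur.
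\end{TheoremA}

\section{Background}

\subsection{K3 fibrations}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

\begin{Definition}\label{def-fib}
An \emph{ADE K3 surface} is a normal projective surface with at worst rational double points whose minimal resolution is a K3 surface.

A \emph{K3 fibration} is a morphism $f\colon X\to B$ from a smooth projective connected threefold onto a smooth projective connected curve over $k$, such that the generic fiber $X_\eta$ is smooth and every closed scheme-theoretic fiber is an ADE K3 surface. Its \emph{Hodge bundle} is $\lambda_f:=f_*\omega_{X/B}$, and its \emph{Hodge degree} is $\deg\lambda_f$.
\end{Definition}

By cohomology and base change, $\lambda_f$ is a line bundle compatible with base change, $\omega_{X/B}=f^*\lambda_f$, $f_*\cO_X=\cO_B$ and $R^1f_*\cO_X=0$.

\begin{Example}\label{ex-cy}
Suppose that $X$ is Calabi--Yau. Then $H^1(B,\cO_B)\subseteq H^1(X,\cO_X)=0$, so $B=\PP^1$. From $\omega_X\cong\cO_X$ we get $\lambda_f\cong\omega_B^{-1}=\cO(2)$.
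\end{Example}

\begin{Fact}\label{fact-k3}
Let $Y$ be an ADE K3 surface over an algebraically closed field of characteristic $p>2$.
\begin{enumerate}[(a)]
\item If $H$ is an ample line bundle on $Y$, then $H$ has no higher cohomology and $H^{3}$ is very ample \textup{\cite[Theorems~6.1 and~8.3]{sd}, \cite[Chapter~2]{huy}}.
\item If $Y$ is smooth, then $c_1\colon\Pic(Y)/p\to H^2_{\mathrm{dR}}(Y)$ is injective \textup{\cite[\S1]{ogus}}.
\end{enumerate}
\end{Fact}

\subsection{Simultaneous resolution}

\begin{Notation}
Let $M$ be an upper bound for the orders of the finite subgroups of $\mathrm{GL}_{22}(\Z)$, and put $n:=M!$. For a non-degenerate lattice $P$, we write $P^\vee$ for its dual and $\disc P:=[P^\vee:P]$.
\end{Notation}

\begin{Lemma}\label{lem-res}
Let $f\colon X\to B$ be a K3 fibration and $p>M$. There are a smooth connected cover $B'\to B$ of degree $n$, a smooth proper algebraic space $\pi\colon Y\to B'$, and a morphism $Y\to X\times_BB'$ which is the minimal resolution on every fiber. The bundle $\pi_*\omega_{Y/B'}$ is the pullback of $\lambda_f$.
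\end{Lemma}

\begin{proof}
In good characteristic, a deformation of rational double points has a simultaneous resolution after pullback along the Weyl cover of the versal deformation space \cite{artin,sb}. The Weyl group of the singularities of a fiber $X_b$ has rank at most $21$, hence order at most $M$. So a simultaneous resolution exists over an extension of $\widehat{\cO}_{B,b}=k[[t]]$ of degree at most $M$. Since $p>M$, one exists over $k[[t^{1/n}]]$.

Define $B'$ by extracting an $n$-th root of a function with simple zeros at a non-empty set of points containing all critical values of $f$. By Artin approximation, the local resolutions exist over \'etale neighborhoods of the critical values in $B'$. They are isomorphisms away from these points, so they glue to an algebraic space $Y$. The last assertion holds because $Y\to X\times_BB'$ is an isomorphism in codimension one.
\end{proof}

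\subsection{One Shimura variety for all degrees}

Let $\Omega:=E_8^{\oplus3}\oplus U^{\oplus2}$ be the even unimodular lattice of signature $(26,2)$. Let $\sS$ be the integral canonical model over $\Z[1/2]$ of the Shimura stack for $\mathrm{SO}(\Omega)$ at level $\mathrm{SO}(\Omega)(\widehat\Z)$ \cite{kisin,mp-spin}. It is a smooth Deligne--Mumford stack of finite type.

On $\sS_\CC$ there is a variation of $\Z$-Hodge structures $\bV_{\mathrm B}$ of weight zero, with fibers isometric to $\Omega$ and Hodge numbers $(1,26,1)$. Its $\ell$-adic completion comes from a lisse sheaf $\bV_\ell$ on $\sS[1/\ell]$. The step $F^1$ of its Hodge filtration comes from a line bundle $\omega$ on $\sS$.

\begin{Fact}[{\cite[\S\S5--6]{mp-spin}, \cite[\S4]{mp-tate}}]\label{fact-special}
Every connected scheme $T\to\sS$ has a positive definite lattice $V(T)$ of \emph{special endomorphisms}, with the following properties.
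\begin{enumerate}[(a)]
\item Morphisms of connected $\sS$-schemes induce isometric pullback maps. If $\ell$ is invertible on $T$, there is an isometric map $V(T)\to\Gamma(T,\bV_\ell)$ compatible with pullback.
\item For a positive definite lattice $\Lambda$, the isometric embeddings $\Lambda\to V(T)$ are classified by a finite unramified morphism $\sZ(\Lambda)\to\sS$.
\item If $T$ is a smooth connected complex variety, then $V(T)$ consists of the global sections of $\bV_{\mathrm B}$ that are everywhere of type $(0,0)$.
\end{enumerate}
\end{Fact}

\begin{Remark}\label{rmk-special}
Part (b), applied to lattices of rank one, has three consequences. The lattice of a geometric point does not change under extension of algebraically closed fields. Special endomorphisms over $\overline K$ are defined over a finite separable extension of $K$. If $T$ is normal and integral with generic point $\eta$, then $V(T)=V(\eta)$.
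\end{Remark}

\begin{Notation}\label{not-S}
Using a neat level structure, the theorem of Baily and Borel, and spreading out, we fix an even integer $N_0$ and a finite \'etale cover $S\to\sS[1/N_0]$ such that $S$ is a quasi-projective $\Z[1/N_0]$-scheme on which $\omega$ is ample. Let $n_0$ be a bound for the degree of this cover.
\end{Notation}

\subsection{The period morphism}

Let $\sM_d$ be the moduli stack over $\Z[1/2]$ of K3 surfaces with a primitive nef and big class of square $2d$. Families are allowed to be algebraic spaces. Let $\widetilde\sM_d\to\sM_d$ be the \'etale double cover trivializing the determinant of primitive $2$-adic cohomology.

Choose a primitive vector $w\in E_8$ with $w^2=2d$. Let $\Lambda_d$ be its orthogonal complement in $E_8$, regarded as a sublattice of $\Omega$ of rank $7$. Then
\[
\Lambda_d^\perp=\langle 2d\rangle\oplus E_8^{\oplus2}\oplus U^{\oplus2}
\]
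is the primitive cohomology lattice in degree $2d$, with the sign of the form reversed.

\begin{Fact}[{\cite[\S\S3--5]{mp-tate}, \cite[\S\S6--7]{mp-spin}; see also \cite[\S\S4--5]{iik}}]\label{fact-period}
There is a morphism $\Phi\colon\widetilde\sM_d\to\sZ(\Lambda_d)$ with the following properties.
\begin{enumerate}[(a)]
\item Over $\CC$, the pullback of $\Lambda_d^\perp\subset\bV_{\mathrm B}$ is the primitive part of $H^2(-,\Z(1))$, with the sign of the form reversed. The same holds for $\bV_\ell$ and $H^2(-,\Z_\ell(1))$ over $\Z[1/2\ell]$.
\item The pullback of $\omega$ is the Hodge bundle of the universal K3 surface.
\item $\Phi$ is \'etale wherever $\widetilde\sM_d$ is smooth over $\Z[1/2]$. The non-smooth locus has dimension at most zero in each characteristic.
\end{enumerate}
\end{Fact}

The last assertion goes back to Ogus \cite[\S2]{ogus}. It is important for us that the primes dividing $d$ are not inverted.

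\subsection{Moduli of embedded surfaces}\label{sec-embedded}

Let $Q_e$ be the open subscheme of the Hilbert scheme over $\Z[1/2]$ that parametrizes ADE K3 surfaces of degree $2e$ in $\PP^{e+1}$, embedded by a complete linear system. The stack $\sK_e:=[Q_e/\mathrm{PGL}_{e+2}]$ is of finite type over $\Z[1/2]$. We denote its Hodge bundle by $\lambda$.

\begin{Fact}[{\cite[Chapters~5 and~6]{huy}}]\label{fact-bb}
The generic fiber $\sK_{e,\Q}$ is a separated Deligne--Mumford stack, and a power of $\lambda$ descends to an ample line bundle on its coarse space.
\end{Fact}

\begin{Lemma}\label{lem-nef}
Let $\cV$ be a vector bundle on $\sK_e$. There are $m,N\ge1$ such that $u^*(\cV\otimes\lambda^m)$ is nef for every morphism $u\colon B\to\sK_e$ from a smooth projective curve in characteristic $p\nmid N$.
\end{Lemma}

\begin{proof}
Choose a finite surjective morphism $Z\to\sK_{e,\Q}$ from a scheme \cite[Th\'eor\`eme~16.6]{lmb}. By Fact~\ref{fact-bb}, $\lambda$ is ample on $Z$, so $\cV\otimes\lambda^m$ is generated on $Z$ by finitely many sections for some $m\ge1$. The finite surjection and the generating sections spread out over some $\Z[1/N]$. For $p\nmid N$, the bundle $u^*(\cV\otimes\lambda^m)$ therefore becomes globally generated on a finite cover of $B$.
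\end{proof}

\section{K3 fibrations in large characteristic}

Non-liftable Calabi--Yau threefolds were discovered by Hirokado \cite{hirokado} in characteristic $3$. Schr\"oer \cite{schroeer} constructed examples in characteristics $2$ and $3$ as smooth pencils of supersingular K3 surfaces, and Ekedahl \cite{ekedahl} studied their deformations. Cynk and van Straten \cite{cvs} found examples for many larger primes among algebraic spaces. The recent problem list \cite[Problem~38]{problems} records an example with $b_3=0$ in characteristic $5$ and asks about characteristic $7$. In the positive direction, the lifting theorems of Yobuko \cite{yobuko} (modulo $p^2$) and of Brantner and Taelman \cite{bt} start from cohomological hypotheses, such as finite height, ordinarity, or torsion-freeness together with degeneration. We make no hypothesis of this kind.

The closest earlier result is in characteristic zero. There Engel, Filipazzi, Greer, Mauri and Svaldi \cite{efgms} prove birational boundedness for Calabi--Yau varieties fibered in abelian varieties, or in symplectic varieties of a fixed deformation type. Like them, we bound the period map before bounding the polarization. The device of embedding all the lattices $\Lambda_d^\perp$ in one unimodular lattice is taken from She \cite{she} and from Orr and Skorobogatov \cite{os}. What has to be added is control that is uniform in $p$. This includes the case where $p$ divides the degree of every polarization.

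\begin{Assumptions}\label{assum}
We fix $g\ge0$ and $D\ge1$. From now on, $f\colon X\to B$ is a K3 fibration over $k$, the curve $B$ has genus $g$, and $1\le\deg\lambda_f\le D$. We put $\kappa:=\overline{k(B)}$ and write $X_\kappa$ for the geometric generic fiber. The words ``bounded'' and ``$p$ large'' refer to constants that depend only on $g$ and $D$.
\end{Assumptions}

\begin{Remark}\label{rmk-P}
Put $P:=\Pic(X_\eta)$. The Picard scheme of $X_\eta$ is \'etale, and $\mathrm{Br}(k(B))=0$ by Tsen's theorem. Hence $P=\Pic(X_\kappa)^G$, where $G$ is the image of the absolute Galois group of $k(B)$. This is a finite group of order at most $M$.

Since $X$ is regular and the fibers are integral, $\Pic(X)\to P$ is surjective, with kernel generated by the fibers. Thus $P$ restricts to every closed fiber $X_b$, and it embeds isometrically in the Picard lattice of the minimal resolution of $X_b$.
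\end{Remark}

\subsection{Primitivity of the polarization}\label{sec-prim}

\begin{Lemma}\label{lem-slope}
Let $p\ge5$, and let $\pi\colon Y\to B'$ be a smooth proper family of K3 surfaces over a smooth projective connected curve. Suppose that $\lambda':=\pi_*\omega_{Y/B'}$ has degree $\delta>0$. Then every non-zero subsheaf of $\mathcal H:=R^2\pi_*\Omega^\bullet_{Y/B'}$ has slope at most $2\delta$.
\end{Lemma}

\begin{proof}
Put $\mathcal E:=R^1\pi_*\Omega^1_{Y/B'}$ and $\mu:=\mu_{\max}(\mathcal E)$. The graded pieces of the Hodge filtration are $\lambda'$, $\mathcal E$ and $\lambda'^{-1}$. Hence $\mu_{\max}(\mathcal H)\le\max(\delta,\mu)$, and we may assume $\mu\ge\delta$.

Let $F$ be the absolute Frobenius of $B'$. The first two graded pieces of the conjugate filtration are $F^*\lambda'^{-1}$ and $F^*\mathcal E$. Let $\mathcal E'\subseteq\mathcal E$ be a subbundle of slope $\mu$ and rank $r\ge1$. The preimage of $F^*\mathcal E'$ in $\mathcal H$ has rank $r+1$ and degree $p(r\mu-\delta)$. Therefore
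\[
\mu\ \ge\ \mu_{\max}(\mathcal H)\ \ge\ \frac{p(r\mu-\delta)}{r+1}\ \ge\ \frac{p(\mu-\delta)}{2}.
\]
It follows that $\mu\le p\delta/(p-2)\le2\delta$.
\end{proof}

\begin{Lemma}\label{lem-prim}
In Lemma~\ref{lem-slope}, assume also that $p>2\delta$. If a line bundle $\xi$ on $Y$ is primitive on the geometric generic fiber, then it is primitive on every fiber.
\end{Lemma}

\begin{proof}
For a prime $\ell\ne p$, the class of $\xi$ is a section of the locally constant sheaf $R^2\pi_*\mu_\ell$. It is non-zero at the generic point by the Kummer sequence, hence non-zero everywhere. So $\xi$ is nowhere divisible by $\ell$.

The de Rham class $s:=c_1(\xi)$ is a horizontal section of $\mathcal H$, and $s\ne0$ by Fact~\ref{fact-k3}(b). Suppose that $\xi$ is divisible by $p$ on the fiber over $b$. Then $s$ vanishes at $b$. Write $s=t^as'$, where $t$ is a local parameter at $b$, $a\ge1$ and $s'(b)\ne0$. Horizontality gives $as'+t\nabla_{\partial/\partial t}s'=0$, so $p\mid a$. The saturation of $\cO_{B'}s$ then has degree at least $p>2\delta$, contradicting Lemma~\ref{lem-slope}.
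\end{proof}

\begin{Corollary}\label{cor-period}
For $p$ large, there are an integer $d\ge1$, a smooth connected cover $B''\to B$ of degree at most $2nn_0$, and a morphism $B''\to\widetilde\sM_d$ with geometric generic fiber $X_\kappa$, such that the induced map $B''\to\sS$ lifts to $S$. The image of $B''$ in $S_k$ is a complete integral curve $C$ with
\[
\deg(\omega|_C)\le 2nn_0D.
\]
\end{Corollary}

\begin{proof}
The restriction to $X_\kappa$ of an ample class on $X$ is a positive multiple of a primitive class $\xi$. This class is $G$-invariant. By Remark~\ref{rmk-P}, it extends to a line bundle on $X$ that is ample on every fiber. Let $Y\to B'$ be as in Lemma~\ref{lem-res}. The pullback of $\xi$ to $Y$ is nef and big on all fibers, and for $p>2nD$ it is primitive on all fibers by Lemma~\ref{lem-prim}. We obtain $B'\to\sM_d$, where $2d=\xi^2$.

Pull back the covers $\widetilde\sM_d\to\sM_d$ and $S\to\sS[1/N_0]$ in turn, and let $B''$ be a connected component of the result. By Fact~\ref{fact-period}(b), the degree of $\omega$ on $B''$ is positive and at most $2nn_0D$. The assertion on $C$ follows.
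\end{proof}

At this point we have no bound on $d$.

\subsection{Special endomorphisms along curves of bounded degree}\label{sec-curves}

\begin{Proposition}\label{prop-curves}
For every $D'$ there are $N,\Delta\ge1$ with the following property. Let $p\nmid N$, let $C\subset S_k$ be a complete integral curve with $\deg(\omega|_C)\le D'$, and let $c\colon\Spec\overline{k(C)}\to C$ be its geometric generic point. Then:
\begin{enumerate}[(a)]
\item $\disc V(c)\le\Delta$.
\item $\rk V(c)$ is the dimension of the space of vectors in $\bV_{2,c}\otimes\Q$ that have finite orbit under the absolute Galois group of $k(C)$.
\item The point $c$ has a lift $\tilde c\colon\Spec W(\overline{k(C)})\to S$, with geometric generic point $c_0$, such that both maps
\[
V(c)\longleftarrow V(\tilde c)\longrightarrow V(c_0)
\]
are bijective.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1: reduction to one family.} Integral projective curves of bounded degree have bounded arithmetic genus. Since $\omega$ is ample, the curves in question are therefore parametrized by a scheme of finite type over $\Z[1/N_0]$, namely an open part of the Hilbert scheme. Let $T$ be an integral closed subscheme of it. By noetherian induction, it suffices to find $N$ and $\Delta$ that work for the geometric points of some non-empty open subset of $T$. If $T$ does not dominate $\Spec\Z$, we let $N$ be its characteristic. So assume that the function field $K$ of $T$ has characteristic zero.

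Let $\cC\to T$ be the universal curve, and let $V_0$ be the lattice of special endomorphisms at the geometric generic point of $\cC_{\overline K}$. By Remark~\ref{rmk-special}, all of $V_0$ is defined over a smooth projective connected curve that is finite over $\cC_{\overline K}$. Spreading out, we obtain:
\begin{itemize}
\item an integral scheme $T'$, smooth and of finite type over $\Z$, with a dominant map to $T$;
\item a smooth projective curve $\cC'\to T'$ with connected geometric fibers;
\item a finite surjective morphism $\cC'\to\cC\times_TT'$, such that $V(\cC')=V_0$.
\end{itemize}
The image of $T'$ contains a non-empty open subset of $T$. We show that $\Delta:=\disc V_0$ and $N:=N_0\Delta$ work there.

\emph{Step 2: monodromy.} Let $t$ be a geometric point of $T'$. By the homotopy exact sequence \cite[Exp.~X, Cor.~1.4]{sga1}, the image of $\pi_1(\cC'_t)$ in $\pi_1(\cC')$ is the kernel of $\pi_1(\cC')\to\pi_1(T')$. Hence the dimension $\rho$ of the space of vectors of $\bV_2\otimes\Q$ with finite orbit under $\pi_1(\cC'_t)$ does not depend on $t$.

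We compute $\rho$ at a complex point $t$ lying over the generic point of $T'$. The vectors with finite orbit are the invariants of the identity component of the algebraic monodromy group, so we may use $\bV_{\mathrm B}\otimes\Q$ instead of $\bV_2\otimes\Q$. By the theorem of the fixed part \cite[Theorem~7.22]{schmid}, these vectors form a constant subvariation of Hodge structures on a finite \'etale cover of $\cC'_t$. If its $(1,-1)$-part were non-zero, it would be the whole line bundle $F^1=\omega$. Then $\omega$ would be trivial on this cover, whereas it has positive degree. So the subvariation is of type $(0,0)$.

By Fact~\ref{fact-special}(c) and Remark~\ref{rmk-special}, its integral vectors are exactly the elements of $V_0$. Thus $V_0$ has rank $\rho$ and is primitive in the fibers of $\bV_{\mathrm B}$. As $\cC'[1/\ell]$ is connected, the map of lisse sheaves
\begin{equation}\label{eq-sat}
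V_0\otimes\Z_\ell\longrightarrow\bV_\ell
\end{equation}
on $\cC'[1/\ell]$ has torsion-free cokernel for every prime $\ell$.

\emph{Step 3: no new special endomorphisms.} Now let $t\in T'(k)$ with $p\nmid N$, and let $C$ be the corresponding curve. Lift $c$ to a geometric generic point of $\cC'_t$, so that $V_0\subseteq V(c)$. The map $V(c)\otimes\Q_2\to\bV_{2,c}\otimes\Q$ is injective, because it is isometric and its source is non-degenerate. Its image consists of vectors with finite orbit, by Remark~\ref{rmk-special}. Hence $\rk V(c)\le\rho=\rk V_0$. This proves (b), since the passage from $C$ to $\cC'_t$ does not change which vectors have finite orbit.

The finite index $[V(c):V_0]$ is not divisible by any prime $\ell\ne p$, because \eqref{eq-sat} has torsion-free cokernel. Its square divides $\disc V_0$, which is prime to $p$. So $V(c)=V_0$, and (a) holds.

\emph{Step 4: the lift.} The scheme $\cC'$ is smooth over $\Z$, so $c$ lifts to a point $\tilde c$ of $\cC'$ with values in $W(\overline{k(C)})$. We get injections $V_0\to V(\tilde c)\to V(c_0)$. By Remark~\ref{rmk-special}, all of $V(c_0)$ extends over the ring of integers of a finite extension of the fraction field of $W(\overline{k(C)})$. It therefore specializes injectively into $V(c)=V_0$. The composite $V_0\to V_0$ is the identity, which proves (c).
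\end{proof}

\subsection{The Picard lattice of the generic fiber}

\begin{Theorem}\label{thm-pic}
For $p$ large, $\Pic(X_\kappa)$ has rank at most $20$ and bounded discriminant.
\end{Theorem}

\begin{proof}
Take $d$, $B''$ and $C$ from Corollary~\ref{cor-period}, and apply Proposition~\ref{prop-curves} with $D'=2nn_0D$. Note that $D'$ does not depend on $d$. We identify $\overline{k(C)}$ with $\kappa$. Let $x\in\widetilde\sM_d(\kappa)$ be the geometric generic point of $B''$, and let $c$ be the corresponding point of $S$. Put $\rho:=\rk V(c)$.

The point $\Phi(x)$ consists of the image of $c$ in $\sS$ and an embedding $\Lambda_d\to V(c)$. Since $V(\tilde c)=V(c)$, this embedding lifts. So $\Phi(x)$ lifts to a $W(\kappa)$-point of $\sZ(\Lambda_d)$ over $\tilde c$. The map $B''\to S_k$ is not constant, so $x$ lies outside the zero-dimensional non-smooth locus, and $\Phi$ is \'etale at $x$. Hence $x$ lifts to a point of $\widetilde\sM_d(W(\kappa))$ over $\tilde c$.

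Let $Y_0$ be the geometric generic fiber of the resulting family of K3 surfaces. Its period point is $c_0$. After descending to a countable algebraically closed subfield and embedding that field in $\CC$, we may regard $Y_0$ and $c_0$ as complex points. The lattice $V(c_0)\cong V(c)$ is then the lattice of Hodge classes in $\bV_{\mathrm B,c_0}\cong\Omega$, and it contains $\Lambda_d$. By Fact~\ref{fact-period}(a), its orthogonal complement is the transcendental lattice of $Y_0$, up to sign. Both $\Omega$ and $H^2(Y_0,\Z)$ are unimodular, so
\[
\disc\Pic(Y_0)=\disc V(c)\le\Delta,\qquad \rk\Pic(Y_0)=22-(28-\rho)=\rho-6.
\]

Specialization embeds $\Pic(Y_0)$ isometrically in $\Pic(X_\kappa)$. On the other hand, divisor classes have finite Galois orbits. By Fact~\ref{fact-period}(a) and Proposition~\ref{prop-curves}(b), the vectors with finite orbit in the primitive part of $H^2(X_\kappa,\Q_2(1))$ form a space of dimension $\rho-7$. Hence $\rk\Pic(X_\kappa)\le\rho-6$. So $\Pic(Y_0)$ has finite index in $\Pic(X_\kappa)$, and $\disc\Pic(X_\kappa)\le\Delta$. The rank is that of a complex K3 surface, so it is at most $20$.
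\end{proof}

\begin{Corollary}\label{cor-P}
For $p$ large, $\disc P$ is bounded.
\end{Corollary}

\begin{proof}
Write $\overline P:=\Pic(X_\kappa)$. The lattice $P=\overline P{}^{\,G}$ contains an ample class, so it is non-degenerate by the Hodge index theorem. It is primitive in $\overline P$, so any $v\in P^\vee$ is the orthogonal projection of some $w\in\overline P{}^{\,\vee}$. Then $|G|\,v=\sum_{\gamma\in G}\gamma w$ lies in $\overline P{}^{\,\vee}$. Thus $|G|\disc\overline P$ kills $P^\vee/P$, and $\disc P\le(M\Delta)^{22}$.
\end{proof}

\subsection{Polarizations of bounded degree}\label{sec-pol}

We need a class of bounded degree that is ample on \emph{all} fibers, including those where the Picard number jumps.

\subsubsection{A lemma on hyperbolic lattices}

The following argument is modeled on Sterk's finiteness theorems for K3 surfaces \cite{sterk}.

\begin{Lemma}\label{lem-lattice}
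Let $P$ be a lattice of signature $(1,r-1)$. There is a constant $d_P$ with the following property. Let $\mathcal P$ be a component of $\{x\in P_\R: x^2>0\}$, and let $A\subseteq\mathcal P$ be open and non-empty. Then there are $x\in A$ and $h\in P\cap\mathcal P$ with $h^2\le d_P$ such that
\[
(v,x)>0\ \Longrightarrow\ (v,h)>0\qquad\text{for all } v\in P^\vee\text{ with } v^2\ge-2.
\]
\end{Lemma}

\begin{proof}
The two components are exchanged by $-1$, so we may fix $\mathcal P$. A non-zero $v$ with $v^2\ge0$ has constant sign on $\mathcal P$. We therefore only need to consider
\[
\mathcal R:=\{v\in P^\vee: -2\le v^2<0\}.
\]
Let $\Gamma$ be the group of isometries of $P$ preserving $\mathcal P$. By reduction theory \cite[Chapter~II]{amrt}, there is a cone $\Pi$ with non-empty interior, spanned by finitely many vectors $x_i\in P\cap\overline{\mathcal P}$, whose $\Gamma$-translates cover $\mathcal P$.

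We claim that $v^\perp$ meets the interior $\Pi^\circ$ for only finitely many $v\in\mathcal R$. For such a $v$, there are $i,j$ for which $a:=(v,x_i)$ and $b:=-(v,x_j)$ are positive integers. The vectors $x_i,x_j$ span a plane of signature $(1,1)$, and $q:=(x_i,x_j)>0$. Write $v=v'+v''$, with $v'$ in this plane and $v''$ in its negative definite complement. Then
\[
-2\ \le\ v^2\ \le\ v'^2=-\frac{a^2x_j^2+2abq+b^2x_i^2}{q^2-x_i^2x_j^2}\ \le\ -\frac{2ab}{q}.
\]
Hence $ab\le q$ and $v''^2\ge-2$. So $v$ lies in a bounded set, which proves the claim.

These finitely many hyperplanes divide $\Pi^\circ$ into finitely many open cones. Choose a vector of $P$ in each cone, and let $d_P$ be the largest of their squares. Since $\mathcal R$ is $\Gamma$-invariant, we may translate $A$ and assume that it meets $\Pi$. It then meets one of the open cones. Take $x$ in the intersection, and let $h$ be the chosen vector of that cone.
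\end{proof}

\subsubsection{Ampleness on every fiber}

\begin{Proposition}\label{prop-pol}
For $p$ large, $X$ has a relatively very ample line bundle $L$ of bounded degree on the fibers.
\end{Proposition}

\begin{proof}
There are finitely many lattices of bounded rank and discriminant. So $d_P$ is bounded, by Corollary~\ref{cor-P}. Let $A\subset P_\R$ be the image of the ample cone of $X$. It is open because $\Pic(X)\to P$ is surjective. Take $x$ and $h$ from Lemma~\ref{lem-lattice}, and extend $h$ to a line bundle $H$ on $X$.

Let $Z$ be an integral curve in a fiber $X_b$, and let $\widetilde Z$ be its strict transform in the minimal resolution $\widetilde X_b$. Intersection with $Z$ defines a vector $v\in P^\vee$, which is the orthogonal projection of $[\widetilde Z]$ to $P_\R$. The complement of $P$ in $\Pic(\widetilde X_b)$ is negative definite, so $v^2\ge\widetilde Z^2\ge-2$. We have $(v,x)>0$ since $x$ comes from an ample class. Hence $H\cdot Z=(v,h)>0$.

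As $h^2>0$, the Nakai--Moishezon criterion shows that $H$ is ample on $X_b$. By Fact~\ref{fact-k3}(a) and base change, $L:=H^3$ is relatively very ample. Its degree on the fibers is at most $9d_P$.
\end{proof}

\subsection{Boundedness and lifting}

\begin{Proposition}\label{prop-hilb}
For $p$ large, $X$ has a very ample line bundle whose space of sections has bounded dimension and whose Hilbert polynomial belongs to a finite set depending only on $g$ and $D$.
\end{Proposition}

\begin{proof}
Let $L$ be as in Proposition~\ref{prop-pol}, of degree $2e$ on the fibers. Only finitely many $e$ occur, so we may fix $e$. For $j\ge1$, the sheaf $E_j:=f_*L^j$ is locally free of rank $r_j=ej^2+2$, and the higher direct images of $L^j$ vanish. The embedding $X\subset\PP(E_1)$ defines a morphism $u\colon B\to\sK_e$ with $u^*\lambda=\lambda_f$.

Let $\mathcal E_j$ be the direct image of $\cO(j)$ from the universal surface over $Q_e$. The scalars of $\mathrm{GL}_{e+2}$ act trivially on $\mathcal{H}om(\mathcal E_1^{\otimes j},\mathcal E_j)$, so this bundle descends to a bundle $\cV_j$ on $\sK_e$. We have $u^*\cV_j=\mathcal{H}om(E_1^{\otimes j},E_j)$. Apply Lemma~\ref{lem-nef} to
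\[
\cV:=\bigoplus_{j=1}^4\bigl(\cV_j\oplus\cV_j^\vee\bigr).
\]
For $p$ large, every quotient bundle of $u^*\cV$ then has slope at least $-mD$, where $m$ depends only on $e$. The bundle $u^*\cV_1=\mathcal{E}nd(E_1)$ has a quotient of slope $\mu_{\min}(E_1)-\mu_{\max}(E_1)$. Therefore
\begin{equation}\label{eq-slopes}
\mu_{\max}(E_1)-\mu_{\min}(E_1)\le mD,\qquad |\mu(E_j)-j\mu(E_1)|\le mD\quad(1\le j\le4).
\end{equation}

Twisting $L$ by a line bundle from $B$, we arrange that $2g<\mu_{\min}(E_1)\le2g+1$. This does not affect \eqref{eq-slopes}. By Serre duality, $H^1(B,E_1(-b-b'))=0$ for all $b,b'\in B(k)$. So $\cO(1)$ is very ample on $\PP(E_1)$, the bundle $L$ is very ample on $X$, and $h^0(X,L)=\chi(X,L)$. By \eqref{eq-slopes}, the integers
\[
\chi(X,L^j)=r_j\bigl(\mu(E_j)+1-g\bigr),\qquad 1\le j\le4,
\]
are bounded. They determine the Hilbert polynomial, which is cubic.
\end{proof}

\begin{Theorem}\label{thm-bounded}
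There are $N\ge1$, a smooth $\Z[1/N]$-scheme $T$ of finite type and a smooth projective morphism $\mathcal X\to T$, all depending only on $g$ and $D$, with the following properties.
\begin{enumerate}[(a)]
\item Every $X$ as in Assumptions~\ref{assum} with $p\nmid N$ is the fiber of $\mathcal X$ at a point of $T(k)$.
\item The relative Hodge and de Rham cohomology sheaves of $\mathcal X\to T$ are locally free and commute with base change.
\end{enumerate}
\end{Theorem}

\begin{proof}
By Proposition~\ref{prop-hilb}, for $p$ large every such $X$ occurs in one of finitely many Hilbert schemes over $\Z$. Let $T_0$ be the disjoint union of their open subschemes parametrizing smooth varieties. It is of finite type over $\Z$.

An integral closed subscheme of $T_0$ either lies over a single prime or has a generic point of characteristic zero. In the second case it has a dense open subscheme that is smooth over $\Z$ and over which (b) holds for the universal family. By noetherian induction, $T_0[1/N]$ is a finite union of such locally closed subschemes for a suitable $N$. Enlarge $N$ so that it is divisible by all primes excluded so far, and let $T$ be the disjoint union of these subschemes.
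\end{proof}

\begin{Corollary}\label{cor-lift}
For $p$ large, $X$ lifts to a smooth projective scheme over $W(k)$. Its crystalline cohomology is torsion-free, its Hodge--de Rham spectral sequence degenerates, and its Hodge diamond is symmetric and belongs to a finite set depending only on $g$ and $D$.
\end{Corollary}

\begin{proof}
Since $T$ is smooth over $\Z[1/N]$, every point of $T(k)$ lifts to $T(W(k))$. By Theorem~\ref{thm-bounded}(b), the Hodge numbers and the dimensions of the de Rham cohomology groups are constant on each of the finitely many components of $T$. In particular they agree with those of the generic fiber of the lift. This gives finiteness, symmetry and degeneration. It also shows that $\dim H^i_{\mathrm{dR}}(X/k)=\rk H^i_{\mathrm{cris}}(X/W(k))$ for all $i$, so the universal coefficient sequence excludes torsion.
\end{proof}

\begin{Corollary}\label{cor-cy}
There is an absolute constant $p_0$ such that every Calabi--Yau threefold $X$ with a K3 fibration in characteristic $p>p_0$ lifts projectively to $W(k)$, together with its morphism to $\PP^1$. The geometric generic fiber of the lift is a Calabi--Yau threefold, and $b_3(X)\ge2$.
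\end{Corollary}

\begin{proof}
By Example~\ref{ex-cy}, Corollary~\ref{cor-lift} applies with $g=0$ and $D=2$. Let $\widetilde X$ be the lift. Since $H^1(X,\cO_X)=H^2(X,\cO_X)=0$, restriction gives $\Pic(\widetilde X)\cong\Pic(X)$. So the relative canonical bundle of $\widetilde X$ is trivial, and $f^*\cO(1)$ lifts. The Leray spectral sequence gives $H^1(X,f^*\cO(1))=0$, so the two sections defining $f$ lift as well. They have no common zero on $\widetilde X$ because they have none on $X$.

By semicontinuity, the geometric generic fiber of $\widetilde X$ is Calabi--Yau. Its third Betti number is at least $h^{3,0}+h^{0,3}=2$, and it equals $b_3(X)$ by smooth and proper base change.
\end{proof}

\begin{Remark}
Some restriction on $p$ is necessary. The examples of \cite{schroeer} satisfy Assumptions~\ref{assum} with $g=0$ and $D=2$. Their fibers have Picard number $22$ and their third Betti number is zero, so the conclusions of Theorem~\ref{thm-pic} and Corollary~\ref{cor-cy} fail for $p=2$ and $p=3$.
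\end{Remark}

\begin{thebibliography}{EFGMS25}

\bibitem[AMRT10]{amrt} A.~Ash, D.~Mumford, M.~Rapoport, Y.-S.~Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge University Press, 2010.

\bibitem[Art74]{artin} M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra 29 (1974), 330--348.

\bibitem[BT24]{bt} L.~Brantner, L.~Taelman, \emph{Deformations and lifts of Calabi--Yau varieties in characteristic $p$}, preprint, 2024.

\bibitem[CvS09]{cvs} S.~Cynk, D.~van Straten, \emph{Small resolutions and non-liftable Calabi--Yau threefolds}, Manuscripta Math. 130 (2009), 233--249.

\bibitem[EFGMS25]{efgms} P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri, R.~Svaldi, \emph{Boundedness of some fibered K-trivial varieties}, preprint, 2025.

\bibitem[EHK+26]{problems} P.~Engel, J.~Hotchkiss, K.~Kemboi, L.~Marquand, A.~Perry, S.~Schreieder, \emph{Open problems in algebraic geometry arising from AI-assisted exploration}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

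\bibitem[Eke03]{ekedahl} T.~Ekedahl, \emph{On non-liftable Calabi--Yau threefolds}, arXiv:math/0306435.

\bibitem[Hir99]{hirokado} M.~Hirokado, \emph{A non-liftable Calabi--Yau threefold in characteristic 3}, Tohoku Math. J. 51 (1999), 479--487.

\bibitem[Huy16]{huy} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[IIK21]{iik} K.~Ito, T.~Ito, T.~Koshikawa, \emph{CM liftings of K3 surfaces over finite fields and their applications to the Tate conjecture}, Forum Math. Sigma 9 (2021), e29.

\bibitem[Kis10]{kisin} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010), 967--1012.

\bibitem[LMB00]{lmb} G.~Laumon, L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[MP15]{mp-tate} K.~Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015), 625--668.

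\bibitem[MP16]{mp-spin} K.~Madapusi Pera, \emph{Integral canonical models for Spin Shimura varieties}, Compos. Math. 152 (2016), 769--824.

\bibitem[Ogu79]{ogus} A.~Ogus, \emph{Supersingular K3 crystals}, Ast\'erisque 64 (1979), 3--86.

\bibitem[OS18]{os} M.~Orr, A.~Skorobogatov, \emph{Finiteness theorems for K3 surfaces and abelian varieties of CM type}, Compos. Math. 154 (2018), 1571--1592.

\bibitem[SB01]{sb} N.~Shepherd-Barron, \emph{On simple groups and simple singularities}, Israel J. Math. 123 (2001), 179--188.

\bibitem[Sch73]{schmid} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973), 211--319.

\bibitem[Sch04]{schroeer} S.~Schr\"oer, \emph{Some Calabi--Yau threefolds with obstructed deformations over the Witt vectors}, Compos. Math. 140 (2004), 1579--1592.

\bibitem[SD74]{sd} B.~Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math. 96 (1974), 602--639.

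\bibitem[SGA1]{sga1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[She17]{she} Y.~She, \emph{The unpolarized Shafarevich conjecture for K3 surfaces}, arXiv:1705.09038.

\bibitem[Ste85]{sterk} H.~Sterk, \emph{Finiteness results for algebraic K3 surfaces}, Math. Z. 189 (1985), 507--513.

\bibitem[Yob19]{yobuko} F.~Yobuko, \emph{Quasi-Frobenius splitting and lifting of Calabi--Yau varieties in characteristic $p$}, Math. Z. 292 (2019), 307--316.

\end{thebibliography}

\end{document}
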